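\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pps}[theorem]{Proposition}
\newtheorem{crl}[theorem]{Corollary}
\newtheorem{lemmaa}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notat}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Moduli of sheaves on a surface, uniformly in the rank]{Irreducibility and generic smoothness of moduli spaces of sheaves on a surface, uniformly in the rank}
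\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,H)$ be a polarized smooth complex projective surface. We prove that there is a number $\Delta_0$, depending only on $(X,H)$, with the following property. For every rank $r\geq 2$ and every determinant, the moduli space of semistable sheaves of normalized discriminant $\Delta\geq\Delta_0$ is nonempty, irreducible, normal, generically smooth and of the expected dimension. Thus the theorems of Donaldson, Gieseker--Li and O'Grady hold as soon as $c_2-\frac{r-1}{2r}c_1^2$ exceeds a linear function of the rank. This order of growth is optimal.
\end{abstract}

\maketitle

\section*{Introduction}

This article concerns the moduli space $M(v,L)$ of Gieseker semistable sheaves of class $v=(r,c_1,c_2)$ and determinant $L$ on a polarized surface $(X,H)$, when the rank $r$ is allowed to grow. The scale-invariant measure of the class $v$ is its normalized discriminant
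$$\Delta(v)=\frac1r\Big(c_2-\frac{r-1}{2r}\,c_1^2\Big),$$
which does not change when the Chern character is multiplied by an integer.

For $r=1$ the moduli space is the Hilbert scheme $X^{[n]}$. It is smooth and irreducible on every surface, and Scala \cite{Sca} showed how to compute the cohomology of its tautological bundles through the McKay correspondence. One motivation for that work was Le Potier's strange duality, which compares sections of determinant line bundles on $X^{[n]}$ with sections on moduli spaces of higher rank. In this comparison the $k$-th power of a line bundle on $X^{[n]}$ is matched with the $k$-th multiple of a Chern character. One therefore needs the spaces $M(v,L)$ for \emph{fixed $\Delta$ and unbounded rank}.

In this range they are well understood on the plane \cite{DLP}, on K3 and abelian surfaces \cite{Yos}, and on some other special surfaces where stability controls the obstructions. On an arbitrary surface the basic results are asymptotic in $c_2$. Donaldson \cite{Don} and Zuo \cite{Zuo} proved generic smoothness in rank two. Gieseker and Li \cite{GL} and O'Grady \cite{OG} proved that in each rank the space $M(v,L)$ is irreducible, normal and generically smooth for large $c_2$. O'Grady, and later Langer \cite{Lan}, gave effective statements. As far as we know, all the available thresholds for $\Delta$ grow with $r$, so that they cover only finitely many multiples of a given class.

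Our main result (theorem \ref{main}) removes the dependence on the rank. There is a number $\Delta_0=\Delta_0(X,H)$ such that, for all $r\geq2$ and all $L$,
\begin{equation*}
\Delta(v)\geq\Delta_0\ \Longrightarrow\
\begin{array}{l}
M(v,L)\text{ is nonempty, irreducible, normal and generically smooth,}\\
\text{of dimension }2r^2\Delta(v)-(r^2-1)\chi(\OO_X).
\end{array}\tag{A}
\end{equation*}
The stack of $\mu$-semistable sheaves has the same properties. For this stack the threshold cannot be smaller than $\chi(\OO_X)-1$ (remark \ref{sharp}), so the rate of growth of $c_2$ in (A) is the right one.

The core of (A) is an estimate valid for all discriminants. Let $Z$ be an irreducible family of $\mu$-semistable sheaves whose general member has an obstruction space $\Ext^2(E,E)_0$ of dimension $h>0$, and let $d(v)$ be the expected dimension of the moduli stack. For every $N$ we find constants $A$ and $B$, independent of $v$, such that
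\begin{equation*}
\dim Z+h-d(v)\leq\max\big(B\tau_+^2+\tau,\,-Nr\big),\qquad \tau=r\Big(1-\frac{\Delta(v)}{A}\Big).\tag{B}
\end{equation*}

The general strategy is that of O'Grady \cite{OG}, explained in \cite[ch.~9]{HL}: one restricts to a curve, reaches the boundary of the family, and lowers $c_2$ by double duals and elementary modifications. Two of its steps have to be replaced to obtain uniformity.

The first is the way the boundary is reached. We show that a closed family $Z$ of semistable sheaves contains a sheaf $E$ with
\begin{equation*}
\dim Z\leq \tfrac32\,r^2\Delta(v)+\dim\Ext^1(E,E|_{3C})+O(r^2),\tag{C}
\end{equation*}
where $C$ is a curve depending only on $(X,H)$. The reason is that a complete family with constant restriction to $3C$ is isotropic for a two-form of Mukai's type \cite{Muk}, \cite{Bot}. We see this by comparing it with a form on a Hilbert scheme of points, in the spirit of Mumford \cite{Mum} and O'Grady \cite{OG92}.

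The second is the descent. The left side of (B) may be of order $r^2$, and the classical argument only increases it by one each time $c_2$ drops by one. We use instead a dichotomy for the maps $E\to E\otimes K_X$, which are dual to the obstructions. If one of them is far from being scalar, it imposes many conditions on the boundary. If none is, then $E$ has a filtration with bounded slopes, and we argue by induction on the rank. The quadratic term in (B) is what allows the two arguments to be combined.

Section \ref{prel} collects estimates that do not depend on the rank, and section \ref{complete} proves (C). Sections \ref{excess} and \ref{induction} prove (B), and section \ref{irred} deduces (A). Two parameter counts are postponed to the appendices. The classical theorem is used for ranks below $2^{13}$, and we make no attempt to compute $\Delta_0$.

\section{Preliminary material}\label{prel}

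The surface $X$ is smooth, connected and projective over $\mathbb C$, with canonical bundle $K$ and geometric genus $p_g$. Replacing $H$ by a multiple, we assume that it is very ample. We write $x_+=\max(x,0)$.

\subsection{Invariants and families}
For a torsion-free sheaf $E$ of rank $r$ put
$$\nu(E)=c_1/r,\qquad \mu(E)=\nu(E)\cdot H,\qquad c(E)=r\Delta(E)=c_1^2/2r-\mathrm{ch}_2 .$$
The \emph{class} of $E$ is $v=(r,c_1,c_2)$, with $c_1\in NS(X)$. Note that $2rc(E)$ is an integer. If $\xi=\nu(F)-\nu(E)$, the Riemann--Roch formula reads
\begin{equation}\label{RR}
\chi(E,F)=\rk E\,\rk F\,\big(\tfrac12\xi(\xi-K)+\chi(\OO_X)-\Delta(E)-\Delta(F)\big).
\end{equation}
If $E$ has a filtration with torsion-free factors $E_i$ of ranks $r_i$, then
\begin{equation}\label{add}
c(E)=\sum c(E_i)-\tfrac12\sum r_i\big(\nu(E_i)-\nu(E)\big)^2 .
\end{equation}

The \emph{width} of $E$ is $\mu_{\max}(E)-\mu_{\min}(E)$. Let $\mc T_e(v)$ be the stack of torsion-free sheaves of class $v$ and width at most $e$. It is of finite type. The stack $\mc T_0(v)$ parametrizes the $\mu$-semistable sheaves, and the Gieseker semistable ones form an open substack $\mc M(v)$.

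A \emph{Higgs field} on $E$ is a map $E\to E\otimes K$. The \emph{scalar} ones are the elements of $H^0(K)$. Set
$$h(E)=\hom(E,E\otimes K)-p_g=\dim\Ext^2(E,E)_0,\qquad d(v)=p_g-\chi(E,E)=2rc-r^2\chi(\OO_X)+p_g .$$
The versal deformation space of $E$ is defined by $h(E)$ equations in $\Ext^1(E,E)$ \cite[\S4.5]{HL}. Hence the dimension of $\mc T_e(v)$ at $E$ lies between $d(v)$ and $d(v)+h(E)$.

\begin{definition}
A \emph{family} is a constructible subset of some $\mc T_e(v)$; its dimension is taken in the sense of stacks. For an irreducible family $Z$, let $h(Z)$ be the value of $h$ at a general member. The \emph{excess} of $Z$ is
$$\ex(Z)=\dim Z+h(Z)-d(v).$$
\end{definition}
We always have $\ex(Z)\leq 2h(Z)$. When we apply a canonical construction to the members of a family, such as the double dual, we first shrink the family so that the construction is flat and $h$ is constant.

\begin{notat}\label{curve}
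We fix a smooth curve $C\in|aH|$, of genus $g$, with $a$ so large that
$$g\geq2,\qquad H^1(K(-C))=0,\qquad C\cdot H>2|K\cdot H|,\qquad C^2\geq g,\qquad K(3C)\text{ is ample}.$$
We also fix a number $e\geq 3|K\cdot H|+2C\cdot H+1$. Unless we say otherwise, the constants implied by $O(\cdot)$ depend only on $X,H,C$ and $e$. \emph{They never depend on the class $v$.}
\end{notat}

\subsection{Estimates on the surface}

\begin{lemma}\label{basic}
Let $E$ and $F$ be torsion-free sheaves.
\begin{enumerate}
\item $h^0(F)\leq\rk F\cdot\sum_{k\geq0}(\mu_{\max}(F)-kH^2+1)_+$.
\item If $\mu_{\max}(F)-\mu_{\min}(E)\leq e$, a subsheaf of rank $n$ of $\mc Hom(E,F\otimes K)$ has $h^0=O(n)$. In particular $h(E)=O(r^2)$ on $\mc T_e(v)$.
\item If $E$ has rank $r$ and width $w$, then $c(E)\geq -rw^2/2H^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we may assume $\mu_{\max}(F)\geq0$. Let $F'\subseteq F$ be the subsheaf generated by the global sections. Its restriction to a general curve of $|H|$ is a globally generated bundle, so its $h^0$ is at most its degree plus its rank. Therefore $h^0(F)\leq h^0(F(-H))+(\mu_{\max}(F)+1)\rk F$, and we iterate. Part (2) follows from (1), because tensor products preserve $\mu$-semistability. Part (3) follows from (\ref{add}) for the Harder--Narasimhan filtration, Bogomolov's inequality and the Hodge index theorem.
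\end{proof}

We use two known results. The first is the classical theorem in bounded rank. Its threshold may be taken independent of $c_1$, since there are finitely many values of $c_1$ up to twisting.

\begin{theorem}[\cite{GL}, \cite{OG}; see {\cite[\S9.3]{HL}}]\label{classical}
Fix $r$ and $n$. If $v$ has rank $r$ and $\Delta(v)$ is large enough, the $\mu$-stable sheaves of class $v$ with $h>0$ form a family of dimension at most $d(v)-n$.
\end{theorem}

The second says that the quotients of length $\lambda$ of a rank $r$ vector bundle, supported at a given point, form a variety of dimension $r\lambda-1$ (\cite{EL}, \cite[theorem 6.A.1]{HL}). Letting the points move gives:

\begin{lemma}\label{quot}
Let $F$ be a vector bundle of rank $r$. The quotients $F\to R$ of length $\lambda$ such that $R|_C$ has length at least $\lambda-m$ form a set of dimension at most $r\lambda+m$.
\end{lemma}
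\begin{proof}
A point of multiplicity $\lambda_x$ contributes $r\lambda_x$ parameters if it lies on $C$, and $r\lambda_x+1$ otherwise. At most $m$ points lie outside $C$.
\end{proof}

\subsection{Restriction to curves}
Let $D\subset X$ be a smooth ample curve and $E$ a torsion-free sheaf of rank $r$. The \emph{surplus} of a subsheaf $S$ of $E|_D$, or of $E|_D/\text{torsion}$, is
$$\delta(S)=\deg S-\rk S\cdot(\nu(E)\cdot D).$$
List the Harder--Narasimhan slopes of $E|_D/\text{torsion}$, each repeated according to its rank, and subtract $\nu(E)\cdot D$ from each. We call the resulting numbers $s_1\geq\dots\geq s_r$ the \emph{relative slopes} of $E$ on $D$. A subsheaf of rank $\rho$ of $E|_D/\text{torsion}$ has surplus at most $s_1+\dots+s_\rho$. The sum of all the $s_i$ is minus the length of the torsion of $E|_D$. For $D=C$ we denote this length by $t(E)$.

Recall that a bundle on $D$ with slopes $\mu_i$, repeated in the same way, has $h^0\leq\sum(\mu_i+1)_+$. It is globally generated if all $\mu_i>2g(D)-1$.

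For $S\subseteq E|_D$ of rank $\rho$, let $E^S$ be the preimage of $S(D)$ in $E(D)$. Then $E\subseteq E^S\subseteq E(D)$ and $E^S/E=S(D)$. Computing Chern characters gives
\begin{equation}\label{modif}
c(E^S)=c(E)-\delta(S)-\frac{\rho(r-\rho)}{2r}\,D^2 .
\end{equation}

\begin{lemma}\label{surplus}
Let $E$ be $\mu$-semistable.
\begin{enumerate}
\item If $E$ is locally free along $C$, its relative slopes on $C$ satisfy $\sum|s_i|\leq 2c(E)+O(r)$.
\item If $E$ is locally free along two distinct smooth curves $D_1,D_2\in|K(3C)|$, then on one of them $\sum|s_i|\leq c(E)+O(r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The largest surplus of a subsheaf is $\frac12\sum|s_i|$. In (1), modify $E$ along a subsheaf of largest surplus. The result has width at most $C\cdot H$, so (\ref{modif}) and lemma \ref{basic}(3) give the claim.

In (2), let $S_k\subseteq E|_{D_k}$ have the largest surplus $\delta_k$. Then $S_2$ injects into $E^{S_1}|_{D_2}$, where its surplus is $\delta_2-O(r)$. Modifying a second time we obtain a sheaf of bounded width. Hence $\delta_1+\delta_2\leq c(E)+O(r)$.
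\end{proof}

\begin{lemma}\label{codim}
Consider a flat family of sheaves of rank $r$ and degree $n$ on $C$, over an irreducible base. Fix $0\leq\rho<r$ and $\delta>0$. The locus where the sheaf has a subsheaf of rank $\rho$ and degree $\rho n/r+\delta$ is closed, and each of its components has codimension at most $r\delta+\rho(r-\rho)(g-1)$.
\end{lemma}
\begin{proof}
The stack of sheaves on $C$ is smooth, so it is enough to treat the universal family. The stack of pairs $S\subset G$ of the given type is irreducible and proper over it. Its dimension is smaller by $-\chi(S,G/S)=r\delta+\rho(r-\rho)(g-1)$. The projection is unramified at the pairs with $S$ and $G/S$ semistable, since there $\Hom(S,G/S)=0$. So its image has the stated codimension.
\end{proof}

\section{Complete families}\label{complete}

In this section $\Gamma$ is the divisor $3C$. We view $f_1,f_2\in H^0(\OO_X(C))$ as rational functions. Then $\omega=df_1\wedge df_2$ is a section of $K(\Gamma)$, and it is exact on $X\setminus C$.

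\subsection{An isotropy statement}
A first-order deformation of a torsion-free sheaf $E$, trivialized along $\Gamma$, has a class $\tilde\xi\in\Ext^1(E,E(-\Gamma))$. The extension is formed by the sections whose restriction to $\Gamma$ is constant. This class lifts the Kodaira--Spencer class $\xi\in\Ext^1(E,E)$. For two such deformations put
$$\sigma_E(\xi,\eta)=\tr(\omega\tilde\xi\circ\eta)\in H^2(K)=\mathbb C .$$
The classes $\tr(\tilde\xi\circ\eta)$ and $\tr(\xi\circ\tilde\eta)$ in $H^2(\OO_X(-\Gamma))$ are equal, since both are the image of $\tr(\tilde\xi\circ\tilde\eta)$. Hence $\sigma_E$ is alternating and does not depend on the lifts.

\begin{pps}\label{isotropy}
Let $\mc E$ be a flat family of torsion-free sheaves parametrized by a smooth projective variety $Y$. Suppose that all the restrictions $\mc E_y|_\Gamma$ are isomorphic to one sheaf $G$. Then $\sigma_{\mc E_y}$ vanishes on the image of the Kodaira--Spencer map, for every $y\in Y$.
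\end{pps}
\begin{proof}
The spaces $\Hom(G,\mc E_y|_\Gamma)$ have constant dimension, so they form a vector bundle on $Y$. Thus $\mc E|_{Y\times\Gamma}$ is Zariski locally on $Y$ a constant family. The construction above then defines a regular two-form $\sigma_{\mc E}$ on the whole of $Y$. We claim that it is exact on a Zariski neighbourhood $U$ of any point $y$. We take $U$ affine, fix a trivialization along $\Gamma$, and shrink $U$ when needed.

For $n\gg0$ choose a surjection $\OO_X(-nH)^{\oplus a}\to\mc E_y$. By Serre vanishing it extends to an exact sequence
$$0\to\mc A\to\OO(-nH)^{\oplus a}\to\mc E\to0$$
on $U\times X$ whose restriction to $U\times\Gamma$ is constant. The sheaf $\mc A$ is locally free, say of rank $b$. For $n'\gg0$, the degeneracy scheme of $b-1$ general sections of $\mc A_y(n'H)$ is finite, reduced and disjoint from $C$. Extending these sections in the same way, we obtain exact sequences
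$$0\to\OO(-n'H)^{\oplus(b-1)}\to\mc A\to\mc I_W\otimes\mc L\to0,\qquad 0\to\mc I_W\otimes\mc L\to\mc L\to\mc L|_W\to0,$$
again constant along $\Gamma$. Here $\mc L$ is a line bundle, and $W\subset U\times(X\setminus C)$ is finite and \'etale over $U$.

The form $\sigma$ is additive in these three sequences. Indeed, the deformation classes and their products respect the filtrations, and the trace of a filtered morphism is the sum of the traces on the factors \cite[V.3.7]{Ill}. The form vanishes for constant families. It also vanishes for $\mc L$, because $H^1(\OO_X(-\Gamma))=0$. Hence $\sigma_{\mc E}=\sigma_{\mc L|_W}$ on $U$. For the structure sheaf of a moving point the pairing is $\pm\omega$ \cite{Muk}, \cite[ch.~10]{HL}. So $\sigma_{\mc E}|_U$ is, up to sign, the trace of $\omega$ along $W\to U$. This is the differential of the trace of $f_1df_2$, which proves the claim.

The kernel of $H^2(Y,\mathbb C)\to H^2(U,\mathbb C)$ is spanned by classes of divisors. So the class of $\sigma_{\mc E}$ has type $(1,1)$ as well as type $(2,0)$, and $\sigma_{\mc E}=0$.
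\end{proof}

\subsection{The dimension of a closed family}

\begin{theorem}\label{closed}
Every nonempty irreducible closed family $Z\subseteq\mc M(v)$ contains a sheaf $E$ such that
$$\dim Z\leq\tfrac32\,rc+\ext^1(E,E|_\Gamma)+O(r^2).$$
Moreover $\ext^1(E,E|_\Gamma)=O\big(r^2+t(E)^2+r\sum|s_i|\big)$, where the $s_i$ are the relative slopes of $E$ on $C$.
\end{theorem}
\begin{proof}
\emph{Step 1.} Fix $n\gg0$. Consider the pairs $(E,s)$, where $E\in\mc M(v)$ and $s\in H^0(E(nH))$ factors through no proper subsheaf with the same reduced Hilbert polynomial. They have a projective fine moduli scheme $P$ (\cite{LP}, \cite[\S12.1]{JS}). The map $P\to\mc M(v)$ is smooth and surjective, of relative dimension $p=\chi(E(nH))$. Let $\tilde Z\subseteq P$ be the preimage of $Z$.

Choose $E_0\in Z$ such that $G=E_0|_\Gamma$ has an endomorphism algebra of maximal dimension. Let $Y_0\subseteq\tilde Z$ be the locus where the restriction to $\Gamma$ is isomorphic to $G$. In a Quot scheme of sheaves on $\Gamma$, the points isomorphic to $G$ form an orbit. The points in the boundary of this orbit have more endomorphisms, so $Y_0$ is closed. The orbit is smooth, and its tangent space has codimension $\ext^1_\Gamma(G,G)=\ext^1(E_0,E_0|_\Gamma)$ in that of the Quot scheme. It is therefore locally defined by that many equations. Hence a resolution $Y$ of a component of $Y_0$ satisfies
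$$\dim Y\geq\dim Z+p-\ext^1_\Gamma(G,G).$$
Let $E$ be the sheaf at a general point of $Y$, and let $I\subseteq\Ext^1(E,E)$ be the image of the Kodaira--Spencer map. Then $\dim I\geq\dim Y-p$, so that $\dim Z\leq\dim I+\ext^1(E,E|_\Gamma)$.

\emph{Step 2.} Let $D\in|K(\Gamma)|$ be the zero divisor of $\omega$. The $1$-jet of the equation of $C$ is a nowhere zero section of the jet bundle of $\OO_X(C)$. The quotient by it is a globally generated bundle of rank two, in which $D$ is the locus where $f_1$ and $f_2$ are dependent. So for general $f_1,f_2$ the curve $D$ is smooth and avoids any given finite set. By lemma \ref{surplus}(2) we can choose $\omega$ so that $E$ is locally free along $D$ and
$$\hom(E,E\otimes K|_D)\leq\sum_{i,j}(s_i-s_j+K\cdot D+1)_+\leq rc+O(r^2),$$
the $s_i$ being here the relative slopes on $D$. This number bounds the dimension of the kernel of
$$\omega:\Ext^1(E,E(-\Gamma))\to\Ext^1(E,E\otimes K)=\Ext^1(E,E)^* .$$
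By proposition \ref{isotropy}, this map sends the lifts of the elements of $I$ into the annihilator of $I$. Therefore
$$2\dim I\leq\ext^1(E,E)+rc+O(r^2)=3rc+O(r^2).$$

For the last assertion, filter $E|_\Gamma$ by the sheaves $E|_C(-kC)$, for $k=0,1,2$. Then write $E|_C$ as the sum of a vector bundle and a torsion sheaf, and use Serre duality on $C$.
\end{proof}

\section{The excess}\label{excess}

\subsection{The main estimate}
Fix an integer $N\geq1$. We choose, in this order, a large integer $B$, a large integer $M$ and a large number $A$. Each is large in terms of $X,H,C,e,N$ and of the preceding ones. For a class $v$ put
$$\tau=r-\frac cA,\qquad \Psi(\tau)=B\tau_+^2+\tau_+,\qquad \Phi(\tau)=\max(B\tau_+^2+\tau,\,-Nr).$$
Thus $\Psi-Nr\leq\Phi\leq\Psi$.

\begin{theorem}\label{estimate}
If $Z\subseteq\mc T_0(v)$ is an irreducible family with $h(Z)>0$, then $\ex(Z)\leq\Phi(\tau)$.
\end{theorem}

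A family with $h(Z)=0$ has $\ex(Z)\leq0$. So the theorem implies $\ex(Z)\leq\Psi(\tau)$ for every irreducible family in $\mc T_0(v)$. We prove it in section \ref{induction}, by induction on $r$ and then on $c$.

\subsection{Filtered sheaves}

\begin{pps}\label{filtered}
Assume theorem \ref{estimate} in ranks less than $r$. Let $W$ be an irreducible family of class $v$, and let $b>0$. Suppose that a general member has a filtration whose factors are torsion-free and $\mu$-semistable, have rank at most $r-b$, and have slopes differing by at most $e$. Then
$$\ex(W)\leq\Psi(\tau)-\tfrac18\,b\,c_+ .$$
\end{pps}
\begin{proof}
There are countably many possible classes for the factors $E_i$. So we may assume that $E_i$ has fixed invariants $r_i,c_i,\Delta_i,\tau_i$, and that it lies in an irreducible family $W_i$ on which $h$ is constant. Here $c_i=c(E_i)\geq0$. Put $n=\sum_{i<j}r_ir_j$.

By lemma \ref{basic}(2), the spaces $\Ext^2(E_i,E_j)$ with $i\neq j$ have total dimension $O(n)$. Counting successive extensions, we find
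$$\dim W\leq\sum\dim W_i-\sum_{i<j}\chi(E_j,E_i)+O(n),\qquad h(W)\leq\sum h(W_i)+O(n).$$
Hence $\ex(W)\leq\sum\Psi(\tau_i)+\sum_{i<j}\chi(E_i,E_j)+O(n)$.

Let $u_i$ be the component of $\nu(E_i)-\nu(E)$ orthogonal to $H$. On $H^\perp$ the form $|u|^2=-u^2$ is positive definite. Put
$$U=\tfrac12\sum r_i|u_i|^2,\qquad
\beta=\sum_{i<j}r_ir_j\big(\Delta_i+\Delta_j+\tfrac14|u_i-u_j|^2\big)=\sum(r-r_i)c_i+\tfrac12rU .$$
Since the differences of slopes are bounded, (\ref{RR}) gives
\begin{equation}\label{f1}
\ex(W)\leq\sum\Psi(\tau_i)-\beta+O(n).
\end{equation}
By (\ref{add}) we have $c\leq\sum c_i+U$. In particular $\beta\geq\frac12bc_+$.

Let $J=\{i:\tau_i>0\}$, and put $T=\sum_J\tau_i$ and $r_J=\sum_Jr_i$. Then $T\leq r_J$ and $T\leq\tau+(U+\sum_{i\notin J}c_i)/A$. On $(-\infty,T]$ the function $\Psi$ has slope at most $3Br_J$, and $r_J\leq r-r_i$ for $i\notin J$. As $A\geq12B$, it follows that $\Psi(T)\leq\Psi(\tau)+\beta/2$. Therefore
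\begin{equation}\label{f2}
\sum\Psi(\tau_i)\leq\Psi(\tau)+\tfrac12\beta-2B\sum_{i<j}(\tau_i)_+(\tau_j)_+ .
\end{equation}
For each pair $i<j$, either $\tau_i\geq r_i/2$ and $\tau_j\geq r_j/2$, or $\Delta_i+\Delta_j\geq A/2$. Hence
$$\tfrac14\beta+2B\sum_{i<j}(\tau_i)_+(\tau_j)_+\geq\tfrac12Bn .$$
Since $B$ is large, this absorbs the term $O(n)$ in (\ref{f1}). Together with (\ref{f2}) it gives $\ex(W)\leq\Psi(\tau)-\beta/4$.
\end{proof}

\subsection{Large and small Higgs fields}

\begin{definition}
A Higgs field $\varphi$ on a sheaf of rank $r$ is \emph{large} if $\varphi-\alpha$ has generic rank at least $r/2$ for every $\alpha\in H^0(K)$.
\end{definition}

The fields of rank less than $r/2$ form a closed cone, which meets $H^0(K)$ only at $0$. Its sum with $H^0(K)$ is therefore closed. So the large fields form an open subset of $\Hom(E,E\otimes K)$.

\begin{lemma}\label{large}
Let $\varphi$ be a large Higgs field on a $\mu$-semistable vector bundle $F$. At a general point of $C$, every eigenspace of $\varphi$ has dimension at most $3r/4$.
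\end{lemma}
\begin{proof}
Suppose not. The eigenvalue concerned is unique, hence rational on $C$. It is also integral, so it is a section of $K|_C$. Lift it to $\alpha\in H^0(K)$, and let $k\geq r/2$ be the rank of $\varphi-\alpha$. Consider the map from $F/\ker(\varphi-\alpha)$ to the saturation of the image. Its rank along $C$ is less than $r/4$, so its determinant vanishes on $C$ to order at least $k/2$. By semistability the divisor of this determinant has degree at most $kK\cdot H$. This contradicts $C\cdot H>2|K\cdot H|$.
\end{proof}

\begin{lemma}\label{small}
Let $E$ be $\mu$-semistable, with $h(E)>0$ and with no large Higgs field. Put $F=E^{\vee\vee}$. There is an integer $j$, with $1\leq j<r/2$, such that:
\begin{enumerate}
\item $h(E)=O(rj)$;
\item every sheaf $F'$ with $F\subseteq F'\subseteq F(C)$ has a filtration as in proposition \ref{filtered}, with $b=j/2$.
\end{enumerate}
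\end{lemma}
\begin{proof}
The cone of fields of rank less than $r/2$ has a component of dimension at least $h(E)$. Let $\varphi$ be a general point of it, and let $j$ be the rank of $\varphi$. A tangent vector to the component at $\varphi$ maps $\ker\varphi$ into $\operatorname{im}\varphi$ at the generic point of $X$. It is thus a section of a subsheaf of $\mc Hom(E,E\otimes K)$ of rank at most $2rj$. Lemma \ref{basic}(2) gives (1).

Extend $\varphi$ to $F$, and write $\mu=\mu(F)$ and $k=|K\cdot H|$. The slopes of $F/\ker\varphi$ lie in $[\mu,\mu+k]$. So $\deg\ker\varphi\geq(r-j)\mu-jk$, while all the slopes of $\ker\varphi$ are at most $\mu$. Let $F_1\subseteq\ker\varphi$ be the Harder--Narasimhan part with slopes at least $\mu-2k-1$. Then $\ker\varphi/F_1$ has rank at most $j/2$. Thus $F_1$ has corank at least $j$ and rank greater than $r/4$.

The slopes of $F/F_1$ are at least $\mu$, by semistability. They are at most $\mu+k$, since this holds for $\ker\varphi/F_1$ and for $F/\ker\varphi$. Let $F_1'$ be the saturation of $F_1$ in $F'$. All the slopes of $F_1'$ and of $F'/F_1'$ lie in $[\mu-2k-1,\ \mu+k+C\cdot H]$. Their Harder--Narasimhan filtrations give (2).
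\end{proof}

\section{The induction}\label{induction}

\subsection{First reductions}
We now prove theorem \ref{estimate}. In rank one $h=0$, and there is nothing to prove. Assume the theorem in ranks less than $r$, and in rank $r$ for all classes with smaller $c$. Suppose that $Z$ is a counterexample:
\begin{equation}\label{contra}
h(Z)>0,\qquad \ex(Z)>\Phi(\tau).
\end{equation}

If $c\leq Ar/2$, then $\Phi(\tau)\geq Br^2/4\geq2h(Z)$, which is impossible. So $c>Ar/2$. In particular $c/8\geq Nr$, and proposition \ref{filtered} with $b=1$ shows that a general member of $Z$ is $\mu$-stable. Since $A$ is large, theorem \ref{classical} then gives $r\geq2^{13}$.

We replace $Z$ by the closure of its $\mu$-stable part in $\mc M(v)$. Every member now has $h\geq h(Z)$, and
\begin{equation}\label{big}
\dim Z\geq 2rc-Nr-O(r^2).
\end{equation}

\begin{notat}
Put $\Lambda=2^{12}B$ and
$$\ell=\max(1,\lceil\Lambda\tau\rceil),\qquad \gamma=\max\Big(1,\frac{\ell^2}{256A}\Big),\qquad \rho_0=\lceil\gamma/r\rceil,\qquad \delta_0=32M\rho_0 .$$
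Then $\ell\leq\Lambda r$. As $A$ is large, $\gamma\leq 2^{-13}r^2$ and $\rho_0\leq2^{-12}r$.
\end{notat}

\begin{lemma}\label{growth}
If $n\geq0$ and $\tau'\leq\min\big(2r,\ \tau+(\ell+n)/A\big)$, then
$$\Phi(\tau')\leq\Phi(\tau)+\frac\gamma2+\frac{rn}{200},\qquad \Psi(\tau')\leq\Psi(\tau)+\frac\gamma2+\frac{rn}{200}.$$
\end{lemma}
\begin{proof}
We have $\tau_+\leq\ell/\Lambda$ and $A\geq\Lambda$. So between $\tau$ and $\tau+\ell/A$ both functions increase by at most
$$\frac\ell A\Big(2B\big(\tau_++\frac\ell A\big)+1\Big)\leq\frac{\ell^2}{1024A}+\frac\ell A\leq\frac\gamma2 .$$
The last step uses $\gamma\geq\sqrt\gamma\geq\ell/(16\sqrt A)$. On $(-\infty,2r]$ their slopes are at most $4Br+1\leq Ar/200$.
\end{proof}

\subsection{Passing to the boundary}
Let $\ell_1=\min(\ell,\max_Zt(E))$, and let $Z_1$ be a component of the locus $\{t\geq\ell_1\}$ in $Z$. By lemma \ref{codim} with $\rho=0$, it is closed of codimension at most $r\ell_1$.

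\begin{lemma}\label{unstable}
Suppose that $\ell_1<\ell$. Then $Z_1$ contains an irreducible closed family $W$, of codimension at most $r\delta_0+O(r\rho_0)$, with the following property. For every $E\in W$, the bundle $E^{\vee\vee}|_C$ has a subsheaf of rank at most $\rho_0$ and surplus at least $\delta_0$. Here the implied constant may also depend on $B$.
\end{lemma}
\begin{proof}
On $Z_1$ we have $t(E)=\ell_1\leq\Lambda r$. We claim that some $E\in Z_1$ has relative slopes with $\sum(s_i-33M)_+\geq Mr$. Otherwise $\sum|s_i|\leq(68M+\Lambda)r$ throughout $Z_1$. Theorem \ref{closed} then bounds $\dim Z_1$ by $\frac32rc$ plus a multiple of $r^2$ that does not depend on $A$. As $c>Ar/2$, this contradicts (\ref{big}).

For such an $E$, let $S_0$ be the part of $V=E|_C/\text{torsion}$ with $s_i>33M$. If $\rk S_0\leq\rho_0$, we keep $S_0$, whose surplus is at least $Mr\geq\delta_0$. Otherwise take a line bundle $L$ on $C$ of degree $\lceil\nu\cdot C\rceil+32M$. Then $S_0\otimes L^{-1}$ is globally generated, so $S_0$ contains $L^{\oplus\rho_0}$. In both cases, after lowering the degree, we obtain a subsheaf of $V$ of rank $\rho$, with $1\leq\rho\leq\rho_0$, and of surplus $\delta\in[\delta_0,\delta_0+1)$.

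The sheaves $V$ form a flat family over the reduced stack $Z_1$. Indeed the torsion of $E|_C$ is generated by the sections of a very negative twist, and these form a space of constant dimension. The slope of $V$ is $\nu\cdot C-\ell_1/r$. By lemma \ref{codim}, the locus where $V$ has a subsheaf of rank $\rho$ and surplus $\delta$ has a component $W$ of codimension at most
$$r\delta+\rho\ell_1+\rho(r-\rho)(g-1)\leq r\delta_0+O(r\rho_0).$$
Finally, $V\subseteq E^{\vee\vee}|_C$.
\end{proof}

If $\ell_1=\ell$ we set $W=Z_1$. In both cases, let $E$ be a general member of $W$ and let $F=E^{\vee\vee}$. Let $W''$ be the family of these bundles $F$, and let $\lambda$ be the length of $R=F/E$. The torsion of $E|_C$ is $\mc Tor_1(R,\OO_C)$, which has the same length as $R|_C$. So $m=\lambda-\ell_1$ is nonnegative.

Passing from $E$ to $F$ lowers $c$ by $\lambda$ and lowers $d$ by $2r\lambda$. It does not lower $h$. Lemma \ref{quot} therefore gives
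\begin{equation}\label{dd}
\ex(Z)\leq\ex(W'')+\codim(W,Z_1)-(r-1)m .
\end{equation}

If $\ell_1<\ell$ we make one more modification. From now on the $s_i$ are the relative slopes of $F$ on $C$. Let $S\subset F|_C$ be the part with $s_i>M$, and let $\rho$ be its rank and $\delta$ its surplus. Lemma \ref{unstable} gives
\begin{equation}\label{sizes}
\delta\geq\delta_0-M\rho_0=\tfrac{31}{32}\delta_0,\qquad \sum(s_i-2M)_+\geq\tfrac{15}{16}\delta_0,\qquad \rho\leq\delta/M .
\end{equation}
Let $W'$ be the family of the bundles $F^S$, with invariants $c'$ and $\tau'$. These bundles have width at most $C\cdot H$. By (\ref{modif}) and lemma \ref{basic}(3),
\begin{equation}\label{cprime}
c-\ell-m-2\delta\leq c'<c,\qquad \tau'\leq2r .
\end{equation}
Lemma \ref{modcount} compares $W''$ with $W'$. We combine it with (\ref{dd}). The error terms are $O(r\delta/M)$, and $M$ is chosen after $B$. Hence
\begin{equation}\label{key}
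\ex(Z)\leq\ex(W')-r(\delta-\delta_0)-G-(r-1)m+\frac{r\delta}{100}.
\end{equation}
Here we may always take $G=0$. If $F$ has a large Higgs field and $\rho\leq r/4$, we may take
$$G=\Big(\frac r4-\rho\Big)\sum(s_i-2M)_+-\rho\delta .$$

\subsection{The three cases}
We show that (\ref{contra}) fails in each of three cases.

\emph{Case 1: $\ell_1=\ell$ and $E$ has a large Higgs field.} A general Higgs field $\varphi$ on $E$ is then large. It extends to $F$ and induces a field on $R$.

We claim that for every $n\geq\ell$ the $\varphi$-invariant quotients of $F|_C$ of length $n$ form a set of dimension at most $rn-\gamma$. By lemma \ref{curvequot} this dimension is less than $rn$, which settles the case $\gamma=1$. If $\gamma>1$, then $\tau>0$ and $\Delta(F)<A$. The number $k$ in that lemma is then at most $64A$, and $\min(r\ell/64,\ \ell^2/4k)\geq\gamma$. This proves the claim.

Now map the pair $(E,\varphi)$ to $(F,\varphi)$. By lemma \ref{surfquot} the fibres have dimension at most $r\lambda+\frac34rm-\frac12\gamma$. So
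$$\dim W+h(W)\leq\dim W''+h(W'')+r\lambda+\tfrac34rm-\tfrac12\gamma .$$
Since $W$ has codimension at most $r\ell$ in $Z$, we get
$$\ex(Z)\leq\ex(W'')-\tfrac12\gamma-\tfrac14rm .$$
By induction $\ex(W'')\leq\Phi(\tau+\lambda/A)$. Lemma \ref{growth} gives $\ex(Z)\leq\Phi(\tau)$.

\emph{Case 2: $\ell_1<\ell$, and either $\delta\geq2\delta_0$ or $E$ has a large Higgs field.} If $\delta\geq2\delta_0$, then $r(\delta-\delta_0)\geq r\delta/2$. Otherwise $\rho\leq64\rho_0\leq r/64$, and (\ref{sizes}) gives
$$r(\delta-\delta_0)+G\geq\Big(-\frac1{32}+\frac{15}{64}\cdot\frac{15}{16}-\frac1{32}\Big)r\delta_0\geq\frac{r\delta}{13}.$$
Either way, (\ref{key}) yields $\ex(Z)\leq\ex(W')-r\delta/20-(r-1)m$.

We have $\ex(W')\leq\Psi(\tau')$. This holds by induction if a general member of $W'$ is $\mu$-semistable, and by proposition \ref{filtered} if it is not. Apply lemma \ref{growth} with $n=m+2\delta$, and note that $\gamma\leq r\rho_0\leq r\delta/(31M)$. We obtain
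$$\ex(Z)\leq\Psi(\tau)-r\delta/40\leq\Psi(\tau)-Nr\leq\Phi(\tau),$$
because $\delta\geq31M\geq40N$.

\emph{Case 3: $E$ has no large Higgs field, and either $\ell_1=\ell$ or $\delta<2\delta_0$.} If $\ell_1=\ell$, we put $W'=W''$. In both situations (\ref{dd}), (\ref{cprime}) and (\ref{key}) give
$$\ex(Z)\leq\ex(W')+r\delta_0-(r-1)m,\qquad c'\geq c-\ell-m-4\delta_0\geq\frac{Ar}4-m .$$
Let $j$ be the integer of lemma \ref{small}. We claim that $\gamma\leq rj$. This is clear if $\gamma=1$. Otherwise $\tau>0$ and $\ell\leq2\Lambda\tau$, while (\ref{contra}) gives
$$B\tau^2<\ex(Z)\leq2h(Z)\leq 2h(E)=O(rj).$$
The claim follows because $A$ is large. It implies $\rho_0\leq j$, and so $\delta_0\leq32Mj$.

By lemma \ref{small}(2) and proposition \ref{filtered}, $\ex(W')\leq\Psi(\tau')-jc'/16$. Lemma \ref{growth} with $n=m+4\delta_0$ now gives
$$\ex(Z)\leq\Psi(\tau)+65Mrj-\frac{Arj}{64}\leq\Psi(\tau)-Nr\leq\Phi(\tau).$$

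The three cases cover all possibilities, and theorem \ref{estimate} is proved.\qed

\subsection{Local structure and existence}

\begin{crl}\label{local}
For every $e\geq0$ and $N\geq1$ there is a number $\Delta(e,N)$ such that the following holds whenever $r\geq2$ and $\Delta(v)\geq\Delta(e,N)$.
\begin{enumerate}
\item The stack $\mc T_e(v)$ is nonempty, normal and a local complete intersection, of pure dimension $d(v)$.
\item The sheaves that are not $\mu$-stable or have $h>0$ form a locus of codimension greater than $Nr$.
\item The locally free sheaves are dense.
\end{enumerate}
\end{crl}
\begin{proof}
The statement for one value of $e$ implies it for the smaller ones, so we may enlarge $e$. Suppose $\Delta(v)\geq(N+1)A$. Then $\Phi(\tau)=-Nr$ and $\Psi(\tau)=0$. By theorem \ref{estimate} and proposition \ref{filtered}, the locus in (2) has dimension less than $d(v)-Nr$. Outside it the stack is smooth of dimension $d(v)$, and every component has dimension at least $d(v)$. So the stack is a local complete intersection of dimension $d(v)$, regular in codimension one, and hence normal.

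The $\mu$-stable sheaves of colength $\lambda\geq1$ in their double dual form a family of dimension at most
$$d(v)+\Psi(\tau+\lambda/A)-(r-1)\lambda\leq d(v)+r\lambda/200-(r-1)\lambda<d(v).$$
This proves (3).

It remains to prove nonemptiness. Fix a basis of $NS(X)$ modulo torsion, and divide each coordinate of $c_1$ into $r$ integers, as evenly as possible. This gives a direct sum of $r$ line bundles, with any prescribed determinant of class $c_1$, whose numerical classes lie at bounded distance from $c_1/r$. We call it a \emph{standard sum}. Its width and its $|\Delta|$ are bounded in terms of $(X,H)$. So for $e$ and $\Delta(v)$ large, one of its subsheaves of finite colength belongs to $\mc T_e(v)$.
\end{proof}

\section{Irreducibility}\label{irred}

Let $\mc T_e(v,L)$ be the fibre of the determinant $\mc T_e(v)\to\mathrm{Pic}(X)$ over $L$. Tensor product defines an \'etale surjection $\mc T_e(v,L)\times\mathrm{Pic}^0(X)\to\mc T_e(v)$. So corollary \ref{local} holds for $\mc T_e(v,L)$, with dimension $d(v)-h^1(\OO_X)$. Since this stack is normal, it remains to show that it is connected.

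We write $F^{(n)}$ for any subsheaf of colength $n$ of a torsion-free sheaf $F$. The Quot scheme of these subsheaves is connected, because they are built in steps of colength one, and each step is parametrized by a scheme over $X$ whose fibres are projective spaces. The relative Quot scheme is proper. Hence the connected component of $F^{(n)}$ depends only on $n$ and on the connected component of $F$.

\subsection{Lowering the discriminant}
With theorem \ref{closed} in hand, the next lemma follows by O'Grady's argument.

\begin{lemma}\label{lower}
Let $e=2C\cdot H$. There is a number $\Delta_1$ with the following property. If $r\geq2$ and $\Delta(v)\geq\Delta_1$, every connected component of $\mc T_e(v,L)$ contains a sheaf $E_0^{(n)}$, where $E_0$ is $\mu$-stable and $\Delta(E_0)\leq\Delta_1+1$.
\end{lemma}
\begin{proof}
Take $\Delta_1\geq\Delta(e,1)$. It is enough to show that every component contains a sheaf that is not locally free. Such a sheaf has the form $F^{(1)}$. We can then repeat the argument for the component of $F$, until $\Delta$ lies in $[\Delta_1,\Delta_1+1]$. At that stage the component still contains a $\mu$-stable sheaf.

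Suppose that a component consists of vector bundles, and let $Z$ be its intersection with $\mc M(v)$. If $\Delta_1$ is large, theorem \ref{closed} gives a bundle $E\in Z$ with $E|_C$ unstable. Let $S\subset E|_C$ be a subbundle of rank $\rho$ and surplus $\delta>0$, and let $Q$ be the quotient. Then $E$ is the kernel of $E^S\to S(C)$. A component $Y$ of the Quot scheme of $E^S|_C$ through this point has dimension at least
$$\chi(Q,S(C))=r\delta+\rho(r-\rho)(C^2-g+1)>\rho(r-\rho).$$

Suppose that all the quotients in $Y$ are locally free. Evaluation at a point of $C$ then maps $Y$ to a Grassmannian of dimension $\rho(r-\rho)$, and so contracts a curve. The Pl\"ucker degree of this curve does not depend on the point of $C$. The quotient would therefore be constant along the curve, which is absurd.

So some quotient has torsion, and its kernel in $E^S$ is not locally free. All the kernels lie between $E(-C)$ and $E(C)$, so they belong to the given component. This is a contradiction.
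\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $(X,H)$ be a polarized smooth complex projective surface, and let $N\geq1$. There is a number $\Delta_0=\Delta_0(X,H,N)$ such that the following holds for every class $v$ of rank $r\geq2$ with $\Delta(v)\geq\Delta_0$, and every line bundle $L$ of class $c_1$.
\begin{enumerate}
\item The stack of $\mu$-semistable sheaves of class $v$ and determinant $L$ is nonempty, irreducible, normal and a local complete intersection of the expected dimension. The sheaves that are not $\mu$-stable or have $\Ext^2(E,E)_0\neq0$ form a locus of codimension greater than $Nr$.
\item The moduli space $M(v,L)$ is a normal irreducible projective variety of dimension
$$2r^2\Delta(v)-(r^2-1)\chi(\OO_X).$$
Its general point is a $\mu$-stable vector bundle with $\Ext^2(E,E)_0=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (2) follows from (1) and corollary \ref{local}, since $M(v,L)$ is the good quotient of an open substack. In (1), only connectedness remains to be proved.

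In this proof, \emph{bounded} means bounded in terms of $X$, $H$ and $\Delta_1$, and $O(\cdot)$ is used in the same sense. All the sheaves that occur have width less than a bounded number $e$. We take $\Delta_0\geq\Delta(e,N)$, and large compared with the bounded quantities. We prove by induction on $r$ that $\mc T_e(v,L)$ is connected when $\Delta(v)\geq\Delta_0$. By normality it is then irreducible, and so are its open substacks $\mc T_{e'}(v,L)$ for $e'\leq e$. For $r=1$ the statement is the connectedness of the Hilbert scheme of points.

Let $r\geq2$. After twisting we may assume that $c_1/r$ is bounded. We write $E\sim E'$ if the two sheaves lie in the same connected component of $\mc T_e(v,L)$. By lemma \ref{lower}, it suffices to connect each sheaf $E_0^{(n)}$ to a subsheaf of one fixed standard sum.

\emph{Step 1: splitting $E_0$.} For large $k$ we have $H^2(E_0(kH))=0$, so
$$h^0(E_0(kH))\geq r\big(k^2H^2/2-O(k)\big).$$
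By lemma \ref{basic}(1), a subsheaf of rank $r'$ has at most $r'\big(k^2H^2/2+O(k)\big)$ sections. So for a bounded $k$ the sections generate a subsheaf of rank at least $r/2$. Thus $E_0$ contains $\OO_X(-kH)^{\oplus\lceil r/2\rceil}$. Let $F_0$ be the saturation of this subsheaf.

The slopes of $E_0/F_0$ are at least $\mu(E_0)$, and its degree is $O(r)$. So its Harder--Narasimhan part with slopes above a suitable bounded number has rank less than $r/12$. Let $F\subset E_0$ be the preimage of this part, and let $Q=E_0/F$. Both $F$ and $Q$ have rank between $r/4$ and $3r/4$, and all their slopes are bounded. By (\ref{add}) and lemma \ref{basic}(3), the quantities $\Delta(F)$, $\Delta(Q)$, $\nu(F)$ and $\nu(Q)$ are bounded. Scaling the extension class gives
$$E_0^{(n)}\sim(F\oplus Q)^{(n)}\sim F^{(n)}\oplus Q,\qquad n=r\Delta(v)+O(r).$$

\emph{Step 2: using the induction.} We have $\Delta(F^{(n)})\geq\frac43\Delta(v)-O(1)\geq\Delta_0$. Let $F_{\rm st}$ be a standard sum with the same rank and determinant as $F$. Let $e'$ bound the widths of $F$, $Q$ and all standard sums. By induction, $F^{(n)}$ is connected to some $F_{\rm st}^{(n')}$ through sheaves of width at most $e'$. Here again $n'=r\Delta(v)+O(r)$. We move the $n'$ points to $Q$ and repeat the argument:
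$$F^{(n)}\oplus Q\sim F_{\rm st}^{(n')}\oplus Q\sim F_{\rm st}\oplus Q^{(n')}\sim(F_{\rm st}\oplus Q_{\rm st})^{(n'')}.$$

\emph{Step 3: sums of line bundles.} It remains to connect the subsheaves of class $v$ of two sums $\bigoplus L_i$ and $\bigoplus L'_i$. These sums have the same determinant, and the numerical classes of their summands lie in a bounded box of the lattice $NS(X)/\text{torsion}$. We can pass from one sum to the other, without leaving the box, by moves that replace two summands $L_1\oplus L_2$ by two others with the same product. To do so, first transfer basis vectors one at a time, and then transfer numerically trivial bundles. All the intermediate sums have bounded $\Delta$, so they have subsheaves of class $v$.

For a bounded $k$, a general section of $(L_1\oplus L_2)(kH)$ gives an exact sequence
$$0\to\OO_X(-kH)\to L_1\oplus L_2\to\mc I_W\otimes L_1\otimes L_2(kH)\to0,$$
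with $W$ finite. Thus $L_1\oplus L_2$ degenerates to a subsheaf of finite colength of $\OO_X(-kH)\oplus(L_1\otimes L_2)(kH)$. This last bundle depends only on $L_1\otimes L_2$. Hence a move does not change the connected component, and the proof is complete.
\end{proof}

\begin{remark}\label{sharp}
The subsheaves of colength $c$ of $\OO_X^{\oplus r}$ are $\mu$-semistable, and they form a family of dimension $(r+1)c-r^2$. If $c/r$ stays below a number smaller than $\chi(\OO_X)-1$, this dimension exceeds $d(v)$ for large $r$. So the number $\Delta_0$ in theorem \ref{main} is at least $\chi(\OO_X)-1$. In particular, the linear bound $c\geq\Delta_0r$ cannot in general be replaced by a sublinear one.
\end{remark}

\appendix

\section{Invariant quotients of finite length}

In this appendix $F$ is a $\mu$-semistable vector bundle of rank $r\geq32$, and $\varphi$ is a large Higgs field on $F$. A quotient is \emph{invariant} if $\varphi$ preserves its kernel.

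\begin{lemmaa}\label{curvequot}
There is a number $k$, with $1\leq k\leq32\Delta(F)+O(1)$, such that for all $n\geq1$ the invariant quotients of $F|_C$ of length $n$ form a set of dimension at most
$$rn-\min(rn/64,\ n^2/4k).$$
\end{lemmaa}
\begin{proof}
Put $V=F|_C$ and consider
$$\theta=\varphi^t\otimes1-1\otimes\varphi^t:V^\vee\otimes V^\vee\to V^\vee\otimes V^\vee\otimes K .$$
By lemma \ref{large}, the centralizer of $\varphi$ at a general point has dimension at most $3r^2/4$. So $\theta$ has generic rank at least $r^2/4$. Let $t_x$ be the length of the torsion of its cokernel at $x$. Comparing the degree of the image with that of its saturation, and using lemma \ref{surplus}(1), we get
$$\sum t_x\leq\sum_{i,j}|s_i+s_j|+O(r^2)\leq4rc(F)+O(r^2).$$
Put $k_x=\lfloor8t_x/r^2\rfloor$ and $k=\max(1,\sum k_x)$. If $z$ is a local parameter at $x$, then at least $r^2/8$ of the elementary divisors of $\theta$ at $x$ divide $z^{k_x}$. Call $x$ \emph{special} if $k_x>0$; there are finitely many such points.

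We stratify the quotients $R=\bigoplus R_x$ by the isomorphism types of the modules $R_x$ and by the special points at which they sit. Let $p$ be the number of nonspecial points in the support; only these points can move. Let $n_1$ be the length of $\bigoplus z^{k_x}R_x$. Then $p\leq n_1$.

Suppose first that $n_1<n/2$. The stratum of all quotients has dimension $p+rn-\dim\End R$. Moreover $\dim\End R_x=\sum_i(\dim z^iR_x/z^{i+1}R_x)^2$. By the Cauchy--Schwarz inequality, $\dim\End R\geq p+(n-n_1)^2/k$. This gives the bound $rn-n^2/4k$.

Suppose next that $n_1\geq n/2$, and trivialize $K$ near the support of $R$. An invariant quotient is given by an element $\psi\in\End R$ and a surjection in the kernel of
$$\alpha:\Hom(V,R)\to\Hom(V,R),\qquad \alpha(u)=\psi u-u\varphi,$$
up to the free action of $\mathrm{Aut}\,R$. On $R\otimes V^\vee\otimes V^\vee$ the map $\alpha$ acts in two ways, one for each factor $V^\vee$. Each of these actions has rank $r\cdot\rk\alpha$ over $\mathbb C$, and their difference is $\pm1\otimes\theta$. Hence $2r\rk\alpha\geq r^2n_1/8$. The invariant quotients in the stratum therefore depend on at most
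$$p+rn-rn_1/16\leq rn-rn/64$$
parameters.
\end{proof}

\begin{lemmaa}\label{surfquot}
Let $\ell\geq1$ and $\gamma\leq r^2/4$. Suppose that for all $n\geq\ell$ the invariant quotients of $F|_C$ of length $n$ form a set of dimension at most $rn-\gamma$. Then the invariant quotients $F\to R$ of length $\lambda=\ell+m$, with $R|_C$ of length at least $\ell$, form a set of dimension
$$q\leq r\lambda+\tfrac34rm-\tfrac12\gamma .$$
\end{lemmaa}
\begin{proof}
Lemma \ref{quot} gives $q\leq r\lambda+m$. This is enough if $m>r/4$.

For a second bound, fix the quotient $R|_C$, of length $\lambda-i$ with $0\leq i\leq m$. We reach $R$ from it in $i$ steps of length one. At each point, the socle of $R|_C$ has dimension at most $r$. So before each step the socle of the current quotient has dimension less than $r+i$, and its kernel in $F$ has fewer than $2r+i$ local generators. Each step thus depends on at most $2r+i+1$ parameters. Hence
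$$q\leq\max_{i}\big(r(\lambda-i)-\gamma+i(2r+i+1)\big)\leq r\lambda-\gamma+m(r+m+1).$$
For $m\leq r/4$, the average of the two bounds gives the claim.
\end{proof}

\section{Elementary modifications and Higgs fields}

\begin{lemmaa}\label{modcount}
Let $M\geq\max(2g,K\cdot C)$, and let $W''$ be an irreducible family of $\mu$-semistable vector bundles of rank $r$. For a general member $F$, let $S\subset F|_C$ be the part with relative slopes $s_i>M$. Assume that it has rank $\rho>0$ and surplus $\delta$. Let $W'$ be the family of the bundles $F'=F^S$. Then
$$\ex(W'')\leq\ex(W')-r\delta-G+O(r\rho)$$
holds with $G=0$. If $F$ has a large Higgs field and $\rho\leq r/4$, it also holds with
$$G=\Big(\frac r4-\rho\Big)\sum(s_i-2M)_+-\rho\delta .$$
The implied constant does not depend on $M$.
\end{lemmaa}
\begin{proof}
\emph{Step 1: the fibres of $W''\to W'$.} Put $Q=F|_C/S$. Every slope of $S$ exceeds every slope of $Q$, so $\hom(S,Q\otimes K)=O(r\rho)$. The bundle $F$ is the kernel of $F'\to S(C)$, and the kernel of $F'|_C\to S(C)$ is $Q$. So the fibre through $F$ is a subvariety $Y$ of a Quot scheme of $F'|_C$. Since $F$ is general, $Y$ is smooth at $F$, and its tangent space $T$ is a subspace of $\mc H=\Hom(Q,S(C))$. By Riemann--Roch and Serre duality,
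$$\dim\mc H=\chi(Q,S(C))+\hom(S,Q\otimes K)=r\delta+O(r\rho).$$
By (\ref{modif}), the expected dimension drops by at least $2r\delta$ from $F$ to $F'$. It is therefore enough to prove
\begin{equation}\label{b1}
\codim(T,\mc H)+h(F')-h(F)\geq G-O(r\rho).
\end{equation}

\emph{Step 2: the obstruction to deforming a Higgs field.} Let $\mc L$ be the space of maps $F\to F\otimes K(C)$ whose restriction to $C$ lies in $\Hom(Q,S\otimes K(C))$. Such a map extends to a map $F'\to F'\otimes K(C)$. The restriction of the extension to $C$ lies in
$$\Hom(S(C),Q\otimes K(C))=\Hom(S,Q\otimes K).$$
Both facts are seen in a local frame adapted to $S$. Hence
\begin{equation}\label{b2}
\dim\mc L\leq\hom(F',F'\otimes K)+O(r\rho).
\end{equation}

Let $\varphi$ be any Higgs field on $F$, and let $\varphi':S\to Q\otimes K$ be the induced map. Put
$$\mc U=\{u\in\mc H:\ \varphi'u=0,\ u\varphi'=0\}.$$
We view $u\in\mc H$ as a section of $\mc End(F)(C)|_C$. The corresponding deformation of $F$ is $(1+\epsilon\tilde u)F$, where $\tilde u$ is a local lift of $u$. Since $h$ is constant on $Y$, the field $\varphi$ extends to this deformation whenever $u\in T$. This means that the commutator $[\varphi,u]$ is the restriction to $C$ of a global map $F\to F\otimes K(C)$. If moreover $u\in\mc U$, this map belongs to $\mc L$. Therefore
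$$\dim[\varphi,T\cap\mc U]\leq\dim\mc L-\hom(F,F\otimes K).$$
On the other hand, $\codim(T,\mc H)\geq\dim[\varphi,\mc U]-\dim[\varphi,T\cap\mc U]$. Together with (\ref{b2}), this proves (\ref{b1}) with $G=\dim[\varphi,\mc U]$. Taking $\varphi=0$ gives the first assertion.

\emph{Step 3: a large field.} Let $\varphi$ be large and $\rho\leq r/4$. For an integer $k\geq0$, let $S_k\subseteq S$ be the part with $s_i>2M+k$, and put $\mc U_0=\Hom(Q,S_0(C))$. Comparing slopes gives $\varphi'(S_0)=0$. Hence the codimension of $\mc U\cap\mc U_0$ in $\mc U_0$ is at most
$$\hom(S,S\otimes K(C))\leq\sum_{i,j\leq\rho}(s_j-s_i+2g-1)_+\leq\rho\delta .$$

Let $p\in C$ be a general point. The bundle $\mc Hom(Q,S_k(C))(-kp)$ is globally generated. So every $u_0\in\Hom(Q_p,(S_k)_p)$ occurs as the coefficient of order $k$ of an element of $\mc U_0$ that vanishes to order at least $k$ at $p$.

The maps $u_0$ that commute with $\varphi(p)$ have their images in the largest $\varphi(p)$-invariant subspace of $(S_k)_p$. Filter this subspace by invariant subspaces with one-dimensional factors. By lemma \ref{large}, each factor contributes at most $3r/4$ to the dimension of the space of such maps. So the map $u_0\mapsto[\varphi(p),u_0]$ has rank at least $(r/4-\rho)\rk S_k$.

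Filtering $[\varphi,\mc U_0]$ by the order of vanishing at $p$, we conclude that
$$\dim[\varphi,\mc U_0]\geq\Big(\frac r4-\rho\Big)\sum_{k\geq0}\rk S_k\geq\Big(\frac r4-\rho\Big)\sum(s_i-2M)_+ .$$
Subtracting $\rho\delta$ gives the required lower bound for $\dim[\varphi,\mc U]$.
\end{proof}

\end{document}
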